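\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ass}{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\tS}{\widetilde S}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Generic spectral edges of periodic graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spectral edges conjecture predicts that a generic periodic operator attains each edge of its spectrum in a single band, at finitely many quasimomenta, and with a nondegenerate Hessian. We settle this conjecture for discrete operators on periodic graphs with generic potentials and edge weights. It holds for every connected $\Z^2$-periodic graph. In any dimension, it holds if and only if the graph contains no \emph{flexible set}, an obstruction that can be checked on the finite quotient. More generally, we show that the smooth critical points of generic band functions form configuration spaces of planar linkages, whose dimension we compute, and that isolated ones are nondegenerate. We also treat periodic metric graphs with generic lengths and couplings, and show that the conjecture fails in dimension two if edges of touching bands are included.
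\end{abstract}
\maketitle

\section{Introduction}

A periodic graph is an infinite graph $\Gamma$ on which $\Z^d$ acts freely with a finite quotient. A \emph{label} $p=(V,E)$ assigns a real number to each orbit of vertices and to each orbit of edges. It defines the operator
\[
(H_pf)(x)=V(x)f(x)+\sum_{y\sim x}E(x,y)f(y).
\]
The spectrum of $H_p$ is the union of the ranges of finitely many band functions $\lambda_j(k)$ of the quasimomentum $k$. We keep $\Gamma$ fixed, let $p$ vary, and study the band functions where they reach the boundary of the spectrum.

The spectral edges conjecture \cite[Conjecture 5.25]{Ku} says that, generically, each such edge is reached by one band, at isolated points, with an invertible Hessian. This is the hypothesis behind effective masses, Liouville theorems and Green's function asymptotics at gap edges. For Schr\"odinger operators on $\R^d$, the first assertion is due to Klopp and Ralston \cite{KR}, and the second for $d=2$ to Filonov and Kachkovskiy \cite{FK}. The whole statement was recently proved by Tao and Yang \cite{TY}.

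Graphs behave differently. An example in \cite{FK} shows that varying the potential alone is not enough, even for $d=2$. The discrete conjecture is therefore posed with both $V$ and $E$ generic \cite{FS2,SS}. Do, Kuchment and Sottile \cite{DKS} proved an algebraic dichotomy for the problem and verified nondegeneracy for weighted Laplacians on one graph with two vertex orbits. Faust and Sottile verified it for further graphs \cite{FS1} and for two infinite families \cite{FS2}, and list the general case as open. Liu \cite{Liu} proved isolation of the extrema for Schr\"odinger operators on the square lattice with coprime periods.

In the opposite direction, Berkolaiko and Kha \cite{BK} found $\Z^3$-periodic quantum graphs on which a band edge is attained, stably, along the configuration space of a planar linkage. Their mechanism also works for discrete graphs, so the existence of counterexamples for $d\ge3$ should be credited to them. For maximal abelian covers, critical manifolds of this kind were described by Alon and Goresky \cite{AG} and by Alon, Berkolaiko and Goresky \cite{ABG}. The question that remains is:
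\begin{center}
\textbf{Which periodic graphs satisfy the spectral edges conjecture?}
\end{center}

We answer it completely. Theorem \ref{thm:two} shows that every connected $\Z^2$-periodic graph does. Theorem \ref{thm:criterion} gives a necessary and sufficient condition in every dimension: linkages are the only obstruction, and they occur exactly when the graph has a flexible set. Both results come from Theorem \ref{thm:structure}, which describes the smooth critical points of generic band functions on an arbitrary periodic graph. Theorem \ref{thm:metric} transfers the positive results to metric graphs.

The strategy is adapted from Alon's work on generic eigenfunctions of compact metric graphs \cite{Al}. There, eigenpairs are assembled into an algebraic \emph{trace space}, and the derivatives of the secular polynomial are identified with the masses of the eigenfunction. An algebraic condition on the trace then either holds identically or generically never holds. In \cite{Al} this dichotomy comes from irreducibility. Our trace space of critical points can have many components, so we apply the dichotomy locally, at a label with algebraically independent coordinates. This device is familiar from rigidity theory \cite{Co}. There are two steps.

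\emph{First step: a persistent degeneracy is a motion of a linkage.} Regard a Bloch eigenfunction $\psi$ as a drawing of $\Gamma$ in the plane $\C$. The gradient of the eigenvalue with respect to the label records the lengths $|\psi(x)|$ and the inner products $\re\overline{\psi(x)}\psi(y)$ along edges. A degeneracy that persists for all nearby labels must preserve these quantities. This leaves only rotations of the connected pieces of the support of $\psi$.

\emph{Second step: counting the motions.} At a zero of $\psi$ adjacent to its support, the eigenvalue equation says that a planar polygon closes up. We show that each orbit of such zeros imposes exactly two independent conditions on the rotations. There are at most $d$ rotation parameters, so for $d=2$ nothing can move.

Section \ref{sec:prelim} fixes notation, and Section \ref{sec:results} states the results. Section \ref{sec:trace} studies the trace space, and Section \ref{sec:crit} describes the critical manifolds. The theorems are proved in Section \ref{sec:proofs}. Section \ref{sec:future} lists problems that we leave open.

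\section{Preliminaries and notation}\label{sec:prelim}

\subsection{Periodic graphs}
The following is assumed throughout.
\begin{ass}
$\Gamma$ is a connected simple graph with a free action $x\mapsto x+n$ of $\Z^d$ by automorphisms. There are finitely many orbits of vertices and of edges.
\end{ass}
Fix a set $W$ of representatives of the vertex orbits. For each edge orbit $e$, fix a representative $\{u_e,v_e+a_e\}$ with $u_e,v_e\in W$ and $a_e\in\Z^d$. Labels form a space $\R^N$.

A \emph{Bloch wave} with quasimomentum $k\in\T^d:=\R^d/2\pi\Z^d$ is a function with $\psi(x+n)=e^{ik\cdot n}\psi(x)$. We identify it with its restriction to $W$ and put $\|\psi\|^2=\sum_{u\in W}|\psi(u)|^2$. Its \emph{support} is $\{u\in W:\psi(u)\neq0\}$. Set
\[
m_u=|\psi(u)|^2,\qquad \rho_e=\overline{\psi(u_e)}\,\psi(v_e+a_e),\qquad
\tau(\psi)=\big((m_u)_u,(2\re\rho_e)_e\big)\in\R^N.
\]
We call $\tau(\psi)$ the \emph{trace} of $\psi$. On Bloch waves, $H_p$ acts as a Hermitian matrix $H(k,p)$ with quadratic form $p\cdot\tau(\psi)$. Its eigenvalues $\lambda_1(k)\le\dots\le\lambda_{|W|}(k)$ are the band functions, and the union of their graphs is the real \emph{Bloch variety}.

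A point $(k,\lambda)$ of the Bloch variety is \emph{regular} if $\lambda$ is a simple eigenvalue, and \emph{multiple} otherwise. Near a regular point, the eigenvalue and a unit eigenvector are analytic in $(k,p)$ \cite{Ka}, and
\begin{equation}\label{eq:HF}
\nabla_p\lambda=\tau(\psi),\qquad \nabla_k\lambda=-2\sum_eE_e\,(\im\rho_e)\,a_e .
\end{equation}
A regular point is \emph{critical} if $\nabla_k\lambda=0$. It is \emph{nondegenerate} if, in addition, the Hessian in $k$ is invertible.

For a nonempty $S\subset W$ put $\tS=S+\Z^d$. The connected components of the subgraph induced on $\tS$ are the \emph{pieces} of $S$. We write:
\begin{itemize}
\item $c(S)$ for the number of orbits of pieces;
\item $\Lambda(S)\subset\R^d$ for the span of the translations that map some piece to itself, and $r(S)=\dim\Lambda(S)$;
\item $\partial S$ for the set of vertices of $W\setminus S$ with a neighbor in $\tS$, and $b(S)=|\partial S|$;
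\item $p_S$ for the labels of the vertices and edges inside $\tS$, and $H_S(k)$ for the principal submatrix on $S$.
\end{itemize}
If $S=W$ then $(c,r,b)=(1,d,0)$, and otherwise $b\geq1$. The edges $\{x,y\}$ with $x\in\partial S$ and $y\in\tS$ lie in pairwise distinct orbits. Their weights are therefore distinct coordinates of $p$, none of which belongs to $p_S$.

\subsection{Semialgebraic sets}
We call a set \emph{definable} if it is semialgebraic with rational coefficients. Quasimomenta enter through the real and imaginary parts of $z=(e^{ik_1},\dots,e^{ik_d})$. By the Tarski--Seidenberg theorem, any first-order condition on definable objects is definable. This includes conditions on eigenvalues, on their derivatives, and on dimensions of fibers. We also use that semialgebraic sets are finite unions of analytic manifolds, and are locally connected by piecewise analytic paths. See \cite[Chapters 2, 5, 9]{BCR}.

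A property holds for \emph{generic} $p$ if it holds outside the zero set of a nonzero polynomial. A point of $\R^N$ is \emph{independent} if its coordinates are algebraically independent over $\Q$. The independent labels form a strongly generic set in the sense of \cite{Al}. The next lemma is standard, and a proof is given in the appendix.

\begin{lem}[The dichotomy]\label{lem:lift}
Let $p\in\R^N$ be independent.
\begin{enumerate}
\item A definable set that contains $p$ contains a neighborhood of $p$. A definable property of all independent points holds generically.
\item Let $B\subset\R^N\times\R^m$ be definable, with $(p,y)\in B$. Then there is an analytic map $y(\cdot)$ near $p$, with $y(p)=y$, whose graph lies in $B$.
\end{enumerate}
\end{lem}
We call the map in (2) a \emph{lift} of $y$. In particular, definable functions are analytic near $p$.

\section{Main results}\label{sec:results}

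\begin{defn}
A \emph{spectral edge} is a boundary point of the spectrum. An operator has \emph{nondegenerate edges} if every point $(k,\lambda)$ of its Bloch variety at which $\lambda$ is a spectral edge is a nondegenerate regular critical point.
\end{defn}
In that case each spectral edge belongs to a single band and, by compactness, is attained finitely many times. These are the three assertions of the conjecture.

\begin{thm}[Dimension two]\label{thm:two}
Let $d=2$. For every $\Gamma$ and generic $p$:
\begin{enumerate}
\item The Bloch variety has finitely many multiple points and finitely many regular critical points, and all of the latter are nondegenerate.
\item $H_p$ has nondegenerate edges.
\end{enumerate}
\end{thm}

\begin{defn}\label{def:flex}
Let $\emptyset\ne S\subsetneq W$ have $c(S)=1$, and fix a piece $P$. We call $S$ \emph{flexible} if the following two conditions hold.
\begin{enumerate}
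\item[i)] Each $x\in\partial S$ is adjacent to three pieces $P+n_x^0$, $P+n_x^1$, $P+n_x^2$, chosen so that the $2b(S)$ vectors
\[
n_x^1-n_x^0,\quad n_x^2-n_x^0\qquad(x\in\partial S)
\]
are linearly independent modulo $\Lambda(S)$.
\item[ii)] $r(S)+2b(S)<d$.
\end{enumerate}
\end{defn}

\begin{thm}[The criterion]\label{thm:criterion}
Let $d\geq1$.
\begin{enumerate}
\item If $\Gamma$ has no flexible set, then for generic $p$ the operator $H_p$ has nondegenerate edges. Moreover, all regular local extrema of its band functions are nondegenerate.
\item If $S$ is flexible, then for a nonempty open set of labels some spectral edge is attained along a manifold of dimension $d-r(S)-2b(S)>0$.
\end{enumerate}
\end{thm}

\begin{rem}
There are no flexible sets for $d\le2$. For $d=3$, a flexible set has $r=0$ and $b=1$. So the conjecture fails precisely when deleting one vertex orbit leaves a finite component that was adjacent to three noncollinear translates of the deleted vertex. The diamond lattice is an example.

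The nearest neighbor graph on $\Z^d$, with any rectangular period lattice, has no flexible set. Indeed, each coordinate line through a vertex of $S$ either stays in $\tS$ or meets an orbit from $\partial S$. Different lines meet different such orbits, so $r+b\geq d$.
\end{rem}

\begin{rem}
It is conjectured in \cite[Section 3]{DKS} that adding parameters cannot destroy generic nondegeneracy. This is false for $d=3$. Take $W=\{u,v\}$, with edges $\{u,v\}$ and $\{v,v+e_j\}$ for $j=1,2,3$. For nonzero weights, both bands are functions of $\sum_j E_j\cos k_j$ with nonvanishing derivative, so they are Morse functions. After adding the edges $\{u,v+e_1\}$ and $\{u,v+e_2\}$, the set $\{u\}$ is flexible.
\end{rem}

The two theorems above are consequences of the following description.

\begin{thm}[Generic critical points]\label{thm:structure}
Let $p$ be independent. Then the multiple points form a set of dimension at most $d-2$. Let $(k,\lambda)$ be a regular critical point whose eigenvector has support $S$, and put
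\[
\delta(S):=d-r(S)+c(S)-1-2b(S).
\]
\begin{enumerate}
\item Near $k$, the critical set of this band function is an analytic manifold $X$ of dimension $\delta(S)$.
\item If $S=W$ then $\delta(S)=0$. Otherwise $\delta(S)\le d-2b(S)\le d-2$.
\item If $\delta(S)=0$, the critical point is nondegenerate.
\item If $k$ is a local extremum, then $c(S)=1$ and the kernel of the Hessian is $T_kX$. If also $\delta(S)>0$, then $S$ is flexible.
\end{enumerate}
\end{thm}

The conjecture is sometimes stated for all extrema of band functions, whether or not they border a gap \cite{DKS,FS2}. By Theorem \ref{thm:two}, for $d=2$ all these extrema are generically isolated. However, they need not belong to a single band.

\begin{prop}[Touching bands]\label{prop:touch}
There is a $\Z^2$-periodic graph with $|W|=3$ such that, for a nonempty open set of labels, $\max\lambda_1=\min\lambda_2$, and this value is attained at conical multiple points.
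\end{prop}
A multiple point is a singular point of the complex Bloch variety. So this graph also violates the critical point conjecture in the form stated in \cite[Section 1]{FS2}.

Finally, give each edge orbit a length $\ell_e>0$ and each vertex orbit a coupling $\gamma_u\in\R$. Let $H_{\ell,\gamma}$ be $-d^2/dx^2$ on the resulting metric graph. Its vertex conditions are that $f$ is continuous and that the outgoing derivatives at $u$ sum to $\gamma_uf(u)$; see \cite{BKu}.

\begin{thm}[Metric graphs]\label{thm:metric}
Suppose that $\Gamma$ has no flexible set, which is automatic for $d\le2$, and that no edge joins two vertices of the same orbit. Then $H_{\ell,\gamma}$ has nondegenerate edges for $(\ell,\gamma)$ in a residual set of full Lebesgue measure.
\end{thm}

\section{The trace space and the linkage map}\label{sec:trace}

In this section and the next, $p$ is independent and $(k,\lambda)$ is a regular critical point. We write $A$ for the Hessian there, $\psi$ for the eigenvector, and $S$ for its support, and we drop $S$ from the notation $c,r,b,\Lambda$. Fix $x_0\in S$. A Bloch wave is \emph{normalized} if it has norm one and is positive at $x_0$. We take $\psi$ and its analytic continuation $\psi(k',p')$ to be normalized.

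The \emph{trace space} $\mathcal T_S$ consists of all $(p',k',\lambda',\psi')$ such that $(k',\lambda')$ is a regular critical point for the label $p'$, and its normalized eigenvector $\psi'$ has support $S$. This set is definable, so our point has a lift inside $\mathcal T_S$.

\begin{lem}\label{lem:first}
If $A\xi=0$, then $\partial_\xi\,\tau(\psi(k,p))=0$, where $\partial_\xi$ is the derivative in $k$ along $\xi$.
\end{lem}
\begin{proof}
Let $\dot p\in\R^N$, and let $\eta$ be the derivative of the lifted quasimomentum along $\dot p$. Differentiating $\nabla_k\lambda=0$ along the lift gives
\begin{equation}\label{eq:eta}
A\eta+\partial_{\dot p}\nabla_k\lambda=0 .
\end{equation}
Pairing with $\xi$ gives $\partial_\xi\partial_{\dot p}\lambda=0$. Now use \eqref{eq:HF}.
\end{proof}

We next describe the deformations that preserve the trace. Let $\Theta$ be the space of functions $\theta:\tS\to\R$ that are constant on each piece, vanish at $x_0$, and satisfy
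\[
\theta(x+n)=\theta(x)+\xi(\theta)\cdot n\qquad(x\in\tS,\ n\in\Z^d)
\]
for some vector $\xi(\theta)\in\R^d$. To specify $\theta$, one chooses any $\xi\in\Lambda^\perp$ and the value on one piece from each orbit, with one value prescribed to be zero. Hence
\begin{equation}\label{eq:dimTheta}
\dim\Theta=d-r+c-1 .
\end{equation}
The function $e^{i\theta}\psi$, extended by zero, is a normalized Bloch wave with quasimomentum $k+\xi(\theta)$. It has the same $m_u$ and $\rho_e$ as $\psi$.

\begin{lem}\label{lem:rot}
Let $\psi_t$ be a continuous path of normalized Bloch waves with continuous quasimomenta $k_t$, starting at $\psi_0=\psi$. If $\tau(\psi_t)$ is constant, then $\psi_t=e^{i\theta_t}\psi$ for a continuous path $\theta_t\in\Theta$ with $\theta_0=0$. If $(k_t,\psi_t)$ is differentiable, so is $\theta_t$.
\end{lem}
\begin{proof}
The moduli $|\psi_t(x)|$ are constant. So the support is constant, and $\psi_t=e^{i\theta_t}\psi$ on $\tS$, where the argument $\theta_t(x)$ is chosen continuously from $\theta_0=0$. Both $\re\rho_e$ and $|\rho_e|$ are constant, so $\rho_e$ is constant by continuity. Thus $\theta_t$ takes equal values at the two ends of each edge in $\tS$. Finally, the Bloch condition and continuity give $\theta_t(x+n)-\theta_t(x)=(k_t-k)\cdot n$.
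\end{proof}

\begin{defn}
The \emph{linkage map} $F:\Theta\to\C^{\partial S}$ is
\[
F(\theta)_x=\sum_{y\sim x,\ y\in\tS}E(x,y)\,e^{i\theta(y)}\psi(y).
\]
\end{defn}
The equation $F(\theta)_x=0$ says that a planar polygon with prescribed side lengths closes up. For any $\theta\in\Theta$, the wave $e^{i\theta}\psi$ satisfies $H_pf=\lambda f$ at every vertex of $\tS$, because $\theta$ is constant on pieces. It also satisfies it trivially at vertices outside $\tS$ that have no neighbor in $\tS$. Therefore
\begin{equation}\label{eq:link}
H_p(e^{i\theta}\psi)=\lambda e^{i\theta}\psi\iff F(\theta)=0 .
\end{equation}
In particular $F(0)=0$. Let $dF$ denote the differential at $0$.

\begin{lem}\label{lem:onto}
The real-linear map $dF:\Theta\to\C^{\partial S}$ is onto.
\end{lem}
\begin{proof}
Consider the lift in $\mathcal T_S$ over a ball around $p$. Since the lifted point is critical, \eqref{eq:HF} shows that the gradient of the lifted eigenvalue is the lifted trace. The entries of the trace that do not correspond to $p_S$ vanish identically. So the lifted eigenvalue depends only on $p_S$, and hence so does its gradient.

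Now move along $p+t\dot p$, where $\dot p$ changes only the weights $E(x,y)$ with $x\in\partial S$ and $y\in\tS$. The trace stays constant, so the lifted eigenvector is $e^{i\theta_t}\psi$ by Lemma \ref{lem:rot}. Differentiating the eigenvalue equation at $x\in\partial S$ gives
\[
(dF\,\dot\theta)_x=-\sum_{y\sim x}\dot E(x,y)\psi(y).
\]
Let $R_x\subset\C$ be the real span of the values $\psi(y)$, $y\sim x$. It is not zero. The numbers $\dot E(x,y)$ are arbitrary, so the range of $dF$ contains $\bigoplus_xR_x$. On the other hand,
\[
(dF\,\theta)_x=i\sum_{y\sim x,\ y\in\tS}E(x,y)\theta(y)\psi(y)\in iR_x
\]
for every $\theta$. Thus $R_x\subset iR_x$, which forces $R_x=\C$.
\end{proof}

\begin{lem}\label{lem:count}
We have $c\le r+1$, and so $\dim\Theta\le d$.
\end{lem}
\begin{proof}
Write $S=S_1\cup\dots\cup S_c$ according to the orbits of pieces. No edge joins different parts. Hence $\psi_j:=\psi|_{S_j}$ is an eigenvector of $H_{S_j}(k)$ with eigenvalue $\lambda$, and this remains true along the lift.

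Take a differentiable family of eigenpairs of $H_{S_j}$ through $(\lambda,\psi_j)$. Suppose the quasimomentum moves with velocity $\eta$, the weights are fixed, and the potential on $S_j$ is raised uniformly at rate $t_j$. First-order perturbation theory gives
\begin{equation}\label{eq:gj}
\dot\lambda=t_j+\eta\cdot g_j,\qquad
g_j:=\|\psi_j\|^{-2}\langle\psi_j,\nabla_kH_{S_j}(k)\psi_j\rangle\in\R^d .
\end{equation}
The family $e^{is\theta}\psi_j$, for $\theta\in\Theta$, has $\dot\lambda=t_j=0$ and an arbitrary $\eta\in\Lambda^\perp$. So $g_j\in\Lambda$.

Now apply \eqref{eq:gj} to the lift, with arbitrary rates $t_1,\dots,t_c$. Every vector in $\R^c$ then has the form $\dot\lambda(1,\dots,1)-(\eta\cdot g_j)_j$. These vectors form a space of dimension at most $1+r$.
\end{proof}

\section{Critical manifolds}\label{sec:crit}

\begin{lem}\label{lem:X}
Near $k$, the critical set of $\lambda(\cdot,p)$ is
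\[
X=\{k+\xi(\theta):\ \theta\in\Theta\text{ small},\ F(\theta)=0\}.
\]
It is an analytic manifold of dimension $\delta(S)$, with $T_kX=\xi(\ker dF)$. The normalized eigenvector at $k+\xi(\theta)\in X$ is $e^{i\theta}\psi$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:onto} and \eqref{eq:dimTheta}, $F^{-1}(0)$ is near $0$ an analytic manifold of dimension $\delta(S)$. If $\theta\in\ker dF$ and $\xi(\theta)=0$, then $\theta\psi$ is a $\lambda$-eigenvector of $H(k,p)$ that vanishes at $x_0$. Simplicity gives $\theta=0$. So $\theta\mapsto k+\xi(\theta)$ embeds a neighborhood of $0$ in $F^{-1}(0)$. Its image consists of critical points, by \eqref{eq:link} and \eqref{eq:HF}, since the numbers $\rho_e$ do not change.

Conversely, a critical point close to $k$ is joined to $k$ by a piecewise analytic path of critical points that stays close to $k$. At each smooth point of the path, its velocity lies in the kernel of the Hessian. Lemma \ref{lem:first} applies at every regular critical point, so the trace is constant along the path. The eigenvalue is constant as well. By Lemma \ref{lem:rot}, the eigenvectors along the path are $e^{i\theta_t}\psi$. They stay close to $\psi$, so $\theta_t$ is small, and $F(\theta_t)=0$ by \eqref{eq:link}.
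\end{proof}

\begin{lem}\label{lem:kernel}
Suppose that $\delta(S)=0$ or that $k$ is a local extremum. Then $\ker A=T_kX$.
\end{lem}
\begin{proof}
Clearly $T_kX\subset\ker A$. Let $A\xi=0$, and put $\phi=\partial_\xi\psi(k,p)$, regarded as a function on all vertices of $\Gamma$. Since $\partial_\xi\lambda=0$,
\begin{equation}\label{eq:phi}
H_p\phi=\lambda\phi,\qquad \phi(x+n)=e^{ik\cdot n}\big(\phi(x)+i(\xi\cdot n)\psi(x)\big).
\end{equation}
Consider the following two types of linear functionals, both of which vanish on $\psi$:
\begin{enumerate}
\item[i)] $L(f)=f(x)$, where $x\notin\tS$;
\item[ii)] $L(f)=f(y)/\psi(y)-f(x)/\psi(x)$, where $\{x,y\}$ is an edge in $\tS$ with $\overline{\psi(x)}\psi(y)\in\R$.
\end{enumerate}

\textbf{Claim:} $L(\phi)=0$ for each such $L$.

We first finish the proof using the claim. Type i) shows that $\phi=0$ outside $\tS$. By Lemma \ref{lem:first}, $\re\overline\psi\phi=0$ at every vertex. So $\phi=i\theta\psi$ on $\tS$ with $\theta$ real. The normalization gives $\theta(x_0)=0$, and \eqref{eq:phi} gives $\theta(x+n)=\theta(x)+\xi\cdot n$. For an edge $\{x,y\}$ in $\tS$, Lemma \ref{lem:first} also gives
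\[
(\theta(y)-\theta(x))\,\im\overline{\psi(x)}\psi(y)=0 .
\]
If the second factor is nonzero, then $\theta(x)=\theta(y)$. If it is zero, type ii) gives the same conclusion. Thus $\theta\in\Theta$. The equation $H_p\phi=\lambda\phi$ on $\partial S$ reads $dF\,\theta=0$, so $\xi\in T_kX$.

We now prove the claim. There is a $\dot p\in\R^N$ such that $\dot p\cdot\tau(f)=|L(f)|^2$ for all Bloch waves $f$, of any quasimomentum. For type i), $\dot p$ is a unit potential on the orbit of $x$. For type ii), use
\[
|L(f)|^2=\frac{|f(x)|^2}{|\psi(x)|^2}+\frac{|f(y)|^2}{|\psi(y)|^2}-\frac{2\re\overline{f(x)}f(y)}{\overline{\psi(x)}\psi(y)} .
\]
By \eqref{eq:HF}, $\partial_{\dot p}\lambda(k',p)=|L(\psi(k',p))|^2$ for $k'$ near $k$. Since $L(\psi)=0$, at $k$ we have
\begin{equation}\label{eq:second}
\partial_{\dot p}\nabla_k\lambda=0,\qquad \partial_{\dot p}\partial_\xi^2\lambda=2|L(\phi)|^2 .
\end{equation}
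Lift $(k,\lambda,\xi)$ inside the definable set of regular critical points equipped with a null vector of the Hessian. Restrict this lift to $p+t\dot p$, and let $\eta$ be the velocity of the quasimomentum at $t=0$. By \eqref{eq:eta} and \eqref{eq:second}, $A\eta=0$. Now differentiate the identity $\xi\cdot A\xi=0$ along the lift. The derivative of $\xi$ does not contribute, because $A\xi=0$. We obtain
\[
\partial_\eta\partial_\xi^2\lambda+2|L(\phi)|^2=0 .
\]
It remains to show that the first term vanishes.

If $k$ is a local extremum, then $\partial_\zeta^3\lambda=0$ for every $\zeta\in\ker A$, as one sees by restricting $\lambda$ to a line. By polarization, $\partial_\eta\partial_\xi^2\lambda=0$.

If $\delta(S)=0$, then by Lemma \ref{lem:X} the point $(z,\lambda)$ is the only regular critical point in some open box with rational corners. By Lemma \ref{lem:lift}(1), that box contains exactly one regular critical point for every label near $p$. For the label $p+t\dot p$, the wave $\psi$ is still an eigenvector with eigenvalue $\lambda$, since $L(\psi)=0$. The eigenvalue is simple for small $t$. It is also critical by \eqref{eq:HF}, since $\dot p$ changes no weight of an edge with $\im\rho_e\ne0$. So the lifted quasimomentum equals $k$ for all small $t$, and $\eta=0$.
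\end{proof}

\begin{lem}\label{lem:ext}
If $k$ is a local extremum, then $c=1$. If also $\delta(S)>0$, then $S$ is flexible.
\end{lem}
\begin{proof}
Let $s$ be a small real periodic function on $\tS$ that is constant on pieces. As in \eqref{eq:link}, $e^{s+i\theta}\psi$ is a $\lambda$-eigenfunction as soon as it satisfies the eigenvalue equation on $\partial S$. By Lemma \ref{lem:onto} and the implicit function theorem, this holds for some small $\theta\in\Theta$. The band function then takes the extremal value $\lambda$ at $k+\xi(\theta)$, so this point is critical and lies in $X$. By Lemma \ref{lem:X}, the moduli of its eigenvector are proportional to those of $\psi$. Thus $s$ is constant, and since $s$ was arbitrary, $c=1$.

Now let $\delta(S)>0$. Then $S\neq W$, and condition ii) of Definition \ref{def:flex} holds. Let $P$ be the piece containing $x_0$. Each $\theta\in\Theta$ equals $\xi\cdot n$ on $P+n$, where $\xi\in\Lambda^\perp$. For $y\in\tS$ choose $n(y)$ with $y\in P+n(y)$. For $x\in\partial S$ let $n_x^0=n(y)$ for one neighbor $y\in\tS$ of $x$. Since $F(0)=0$,
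\[
(dF\,\theta)_x=i\sum_{y\sim x,\ y\in\tS}E(x,y)\psi(y)\ \xi\cdot(n(y)-n_x^0).
\]
By Lemma \ref{lem:onto}, the real and imaginary parts of these expressions are $2b$ independent linear functionals on $\Lambda^\perp$. Expand their nonzero exterior product by multilinearity. Some term is nonzero, and it selects for each $x$ two of the vectors $n(y)-n_x^0$. The $2b$ selected vectors are independent modulo $\Lambda$, which is condition i).
\end{proof}

\section{Genericity theorems}\label{sec:proofs}

We need two more lemmas, both about multiple points.

\begin{lem}\label{lem:multiple}
For independent $p$, the set of multiple points has dimension at most $d-2$.
\end{lem}
\begin{proof}
Suppose not. Then there is a $(d-1)$-dimensional analytic manifold $\Sigma\subset\T^d$ carrying an analytic eigenvalue of constant multiplicity $M\ge2$. Fix $k\in\Sigma$, a normal vector $w$ to $\Sigma$ at $k$, and let $K$ be the eigenspace.

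Along any differentiable path on which the multiplicity is preserved, the derivative of $H$ compresses to a scalar on $K$. This applies to directions tangent to $\Sigma$. It also applies to a lift, in any direction $\dot p$, inside the definable set of eigenvalues of multiplicity $M$. Hence the compression of $\partial_{\dot p}H$ is always a linear combination of the identity and the compression of $\partial_wH$.

Choose an orthonormal basis $\psi_1,\dots,\psi_M$ of $K$ that diagonalizes the latter. Taking $\dot p$ to be a unit potential at $u$ gives $\overline{\psi_1(u)}\psi_2(u)=0$. So $\psi_1$ and $\psi_2$ have disjoint supports.

Let $Y_S(p)$ be the set of $(k,\lambda)$ that admit an eigenvector with support exactly $S$. We have shown that
\[
\dim\big(Y_S(p)\cap Y_{S'}(p)\big)\ge d-1
\]
for some disjoint nonempty sets $S,S'$. By Lemma \ref{lem:lift}(1), this persists when a small constant $t$ is added to the potential on $S$. That change shifts $Y_S$ by $t$ in the $\lambda$ direction and leaves $Y_{S'}$ unchanged. Therefore
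\[
\{(k,\lambda,t):\ (k,\lambda-t)\in Y_S(p),\ (k,\lambda)\in Y_{S'}(p)\}
\]
has dimension at least $d$. Its projection to $k$ has finite fibers. So for an open set of $k$ there is an eigenvector $\psi$ with support $S\ne W$.

In this open set, choose $k$ so that the coordinates of $p$ and $z$ together are algebraically independent. This is possible because a nonzero polynomial vanishes only on a null subset of the torus. The discriminant of $H_S(k)$ is a Laurent polynomial in $(p_S,z)$ with integer coefficients. It is not identically zero, as $E=0$ shows. So $H_S(k)$ has simple spectrum, and $\psi$ can be scaled to have values algebraic over $\Q(p_S,z)$. For $x\in\partial S$, the equation $\sum_{y\sim x}E(x,y)\psi(y)=0$ is then a nontrivial relation over the algebraic closure of this field, among weights that do not belong to $p_S$. This contradicts independence.
\end{proof}

The next lemma is a discrete counterpart of the theorem of Klopp and Ralston \cite{KR}.

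\begin{lem}\label{lem:simple}
For independent $p$, every point $(k,\lambda)$ of the Bloch variety at which $\lambda$ is a spectral edge is a regular extremum of a band function.
\end{lem}
\begin{proof}
Replacing $p$ by $-p$ if necessary, assume that an interval $(\lambda,\lambda+\varepsilon)$ misses the spectrum. Then, for some $j$, we have $\lambda=\max\lambda_j=\lambda_j(k)$, and all higher bands lie strictly above $\lambda$. The function $G(p')=\max_{k'}\lambda_j(k',p')$ is definable, so it is differentiable at $p$.

Suppose that the eigenspace $K$ at $(k,\lambda)$ has dimension at least two. For $u\in W$, the form $|f(u)|^2$ on $K$ has smallest eigenvalue $0$ and largest eigenvalue $\mu_u\ge0$. Adding $t$ to $V(u)$ changes $\lambda_j(k)$ by $\max(t\mu_u,0)+O(t^2)$, and $G$ changes by at least this amount. Positive $t$ gives $\partial G/\partial V(u)\ge\mu_u$, while negative $t$ gives $\partial G/\partial V(u)\le0$. Hence $\mu_u=0$ for every $u$, which is impossible.
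\end{proof}

\subsection{Proofs of Theorems \ref{thm:structure} and \ref{thm:two}}
\begin{proof}[Proof of Theorem \ref{thm:structure}]
The statement about multiple points is Lemma \ref{lem:multiple}. Part (1) is Lemma \ref{lem:X}, and part (2) follows from Lemma \ref{lem:count}. Parts (3) and (4) follow from Lemmas \ref{lem:kernel} and \ref{lem:ext}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
The assertions are definable in $p$, so by Lemma \ref{lem:lift}(1) we may assume that $p$ is independent. For $d=2$, Theorem \ref{thm:structure} gives $\delta(S)=0$ at every regular critical point, so all of them are nondegenerate. The regular critical points and the multiple points form semialgebraic sets of dimension at most zero, which are finite. Part (2) now follows from Lemma \ref{lem:simple}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:criterion}}
For part (1) we may again assume that $p$ is independent. If there is no flexible set, then Theorem \ref{thm:structure}(4) gives $\delta(S)=0$ at every regular local extremum. Such an extremum is nondegenerate by Theorem \ref{thm:structure}(3). Lemma \ref{lem:simple} completes the proof of (1).

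For part (2), let $S$ be flexible, with piece $P$ and vectors $n_x^j$. We construct one label and check that its properties are stable.

Inside $\tS$ take $V=0$ and $E=1$. By the Perron--Frobenius theorem, the largest eigenvalue $\lambda_0$ of $H_S(0)$ is simple and has a positive periodic eigenvector $\psi$. Replacing a vector by its modulus shows that $H_S(k)\le\lambda_0$ for all $k$. For $\xi\in\Lambda(S)^\perp$, let $\psi_\xi$ equal $e^{i\xi\cdot n}\psi$ on $P+n$ and zero outside $\tS$. It is a Bloch wave with quasimomentum $\xi$. It is a $\lambda_0$-eigenfunction of $H_p$ precisely when
\begin{equation}\label{eq:construct}
\sum_{y\sim x}E(x,y)\psi_\xi(y)=0\qquad(x\in\partial S).
\end{equation}

For each $x\in\partial S$ and $j=0,1,2$, choose a neighbor $y_x^j\in P+n_x^j$ and put $E(x,y_x^j)=1/\psi(y_x^j)$. Set all remaining weights to zero, and put $V=\lambda_0+1$ outside $\tS$. Then \eqref{eq:construct} becomes
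\[
1+e^{i\xi\cdot(n_x^1-n_x^0)}+e^{i\xi\cdot(n_x^2-n_x^0)}=0\qquad(x\in\partial S).
\]
By condition i), the $2b$ phases here are independent linear functionals on $\Lambda(S)^\perp$. Setting them equal to $2\pi/3$ and $4\pi/3$ gives a solution at which the system has surjective differential.

For all nearby labels, $\lambda_0$ and $\psi$ change continuously, and we still have $H_S(k)\le\lambda_0<H_{W\setminus S}(k)$ for all $k$. The min--max principle gives
\[
\lambda_{|S|}(k)\le\lambda_0<\lambda_{|S|+1}(k)\qquad(k\in\T^d).
\]
By the implicit function theorem, \eqref{eq:construct} still has a manifold of solutions of dimension $d-r-2b$. On it, $\lambda_0$ is an eigenvalue. So $\lambda_0$ is a spectral edge attained along this manifold. \qed

\subsection{Proof of Proposition \ref{prop:touch}}
The idea is that real symmetric matrices have double eigenvalues in codimension two. Let $W=\{u_1,u_2,u_3\}$ span a triangle, and add the edge orbits
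\[
\{u_1,u_1+e_1\},\quad\{u_2,u_2+e_2\},\quad\{u_3,u_3+e_1\},\quad\{u_3,u_3+e_2\}.
\]
For every label, $H(k,p)$ is real symmetric and depends affinely on $s=(2\cos k_1,2\cos k_2)$. Let $p_0$ have $V=1$, weights $1$ on the triangle, and weights $\varepsilon,\varepsilon,-\varepsilon,-\varepsilon$ on the added edges. Then $H(k,p_0)$ is the all-ones matrix plus $\diag(t)$, where $t=\varepsilon(s_1,s_2,-s_1-s_2)$. Its determinant is $t_1t_2t_3-|t|^2/2$. So, for small $\varepsilon>0$, we have $\lambda_1<0<\lambda_2$ whenever $s\neq0$.

At $s=0$, zero is a double eigenvalue with eigenspace $K=(1,1,1)^\perp$. Near $(0,p_0)$, the two lower eigenvalues are those of an analytic real symmetric $2\times2$ matrix $M(s,p)$. Its linear part in $s$ at $(0,p_0)$ is the compression of $\diag(t)$ to $K$. This compression has trace $\frac23\sum_j t_j=0$. It vanishes only if $t_i+t_j=0$ for all $i\ne j$, that is, only if $s=0$. Thus the linear part is an isomorphism onto the traceless symmetric matrices.

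By the implicit function theorem, each $p$ near $p_0$ has a point $s_p$ near $0$ with $M(s_p,p)=\lambda_pI$. The linear part at $s_p$ is close to the one above. So, on a ball around $s_p$ whose radius does not depend on $p$, both $\lambda_p-\lambda_1$ and $\lambda_2-\lambda_p$ are at least a positive constant times $|s-s_p|$. Outside this ball, $\lambda_1<\lambda_p<\lambda_2$ by compactness. Finally, $k\mapsto s$ is a local diffeomorphism over $s_p$, so the four corresponding quasimomenta are conical points. \qed

\subsection{Proof of Theorem \ref{thm:metric}}
Let $\mu_j(k)$ be the band functions of $H_{\ell,\gamma}$. Call an energy $\mu$ \emph{resonant} if $\mu=(n\pi/\ell_e)^2$ for some edge orbit $e$ and integer $n\ge1$.

\emph{Nonresonant edges.} Put $\kappa=\sqrt\mu$. Solving the equation on each edge identifies the Bloch eigenfunctions of nonresonant energy $\mu$ with the kernel of $H(k,p(\mu,\ell,\gamma))$, where
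\[
V(u)=\gamma_u+\sum_{e\sim u}\kappa\cot\kappa\ell_e,\qquad E_e=-\kappa/\sin\kappa\ell_e .
\]
These expressions are real analytic in $\mu$, including at $\mu\le0$. The $\mu$-derivative of this matrix is negative definite. Indeed, its quadratic form is minus the squared $L^2$ norm, over one period, of the edgewise solution with the given vertex values.

It follows that a nonresonant spectral edge $\mu$ of $H_{\ell,\gamma}$ makes $0$ a spectral edge of $H_{p(\mu,\ell,\gamma)}$, with the same multiplicities. At regular points the two Hessians differ by a positive factor, by implicit differentiation.

Let $B\subset\R^N$ be the semialgebraic set of labels for which $0$ is a spectral edge that violates nondegeneracy. The labels without nondegenerate edges form a set of dimension at most $N-1$, by Theorem \ref{thm:criterion}. That set is a union of lines, obtained by adding constants to $V$, and each such line meets $B$ in finitely many points. Hence $\dim B\le N-2$.

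For fixed $\mu$, the map $(\ell,\gamma)\mapsto p$ has discrete fibers. Thus the nonresonant triples $(\mu,\ell,\gamma)$ with $p\in B$ form a locally semianalytic set of dimension at most $N-1$. It is a countable union of analytic manifolds of at most that dimension \cite{BM}. Its projection to $(\ell,\gamma)$ is therefore a countable union of compact null sets.

\emph{Resonant edges.} Fix $j,e,n$, put $\mu=(n\pi/\ell_e)^2$, and consider the closed set of $(\ell,\gamma)$ for which $\max\mu_j=\mu$. Suppose that the ratios of distinct lengths are irrational. We claim that each line $\gamma+t(1,\dots,1)$ meets this set at most once.

Otherwise it contains two values $t_1<t_2$. Choose $k$ at which the maximum is attained for $t_1$. Since $\mu_j(k)$ is nondecreasing in $t$, it equals $\mu$ on all of $[t_1,t_2]$. The derivative in $t$ of an analytic eigenvalue branch is $\sum_{u\in W}|f(u)|^2$, for a unit eigenfunction $f$. So some eigenfunction of energy $\mu$ vanishes at all vertices. It then vanishes on every edge outside the orbit $e$. By hypothesis, each vertex meets at most one edge of this orbit. The vertex condition makes the derivative of $f$ vanish there too, so $f=0$, a contradiction.

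By Fubini's theorem the closed set is null, and hence nowhere dense. The same argument applies to $\min\mu_j$, choosing $k$ at which the minimum is attained for $t_2$. So, outside countably many closed null sets, no spectral edge is resonant and every spectral edge is nondegenerate. \qed

\section{Future work}\label{sec:future}

\subsection{Smaller families of labels}
The proofs vary potentials and edge weights independently. They do not cover Schr\"odinger operators with prescribed weights, the weighted Laplacians of \cite{DKS}, or metric graphs with standard vertex conditions and generic lengths. In each case the trace has fewer entries, and Lemma \ref{lem:rot} is no longer available. For the last family, it would be interesting to know whether $d=2$ admits any stable degeneracy other than those caused by eigenfunctions supported on a single orbit of edges.

\subsection{Saddle points and complex critical points}
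Theorem \ref{thm:criterion} decides which graphs have stable degenerate regular extrema. Theorem \ref{thm:structure} also allows critical manifolds of saddle points with $c(S)>1$, and we have not determined which supports of this type occur. For complex quasimomenta, left and right eigenvectors may have different supports. We do not know whether, for $d=2$, all complex critical points with a simple eigenvalue are generically nondegenerate.

\appendix
\section{Definable sets at independent points}

\begin{proof}[Proof of Lemma \ref{lem:lift}]
A definable set is described by the signs of finitely many nonzero rational polynomials. None of them vanishes at $p$, so their signs are constant near $p$. Independent points are dense, so any point where none of them vanishes has the same signs as some independent point. This proves (1).

For (2), reorder the coordinates so that $y_1,\dots,y_s$ is a transcendence basis of $\Q(p,y)$ over $\Q(p)$. Then $q=(p,y_1,\dots,y_s)$ is independent. Each remaining coordinate $y_i$ is a simple root of a polynomial with coefficients in $\Q[q]$, namely its minimal polynomial with denominators cleared. On a small rational box around $q$, this root continues to an analytic function $Y_i(q')$. The function $Y_i$ is definable, because it is the only root in a fixed rational interval.

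The set of $q'$ in the box with $(q',Y(q'))\in B$ is definable and contains $q$. By (1), it contains a neighborhood of $q$. Keeping $y_1,\dots,y_s$ fixed gives the required lift.
\end{proof}

\end{document}
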